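\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,dsfont}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\1}{\mathds{1}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\phi}{\varphi}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\supp}{supp}

\title{The exchange energy has no local gradient expansion}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We compute the first correction to Dirac's formula for the Coulomb exchange energy of a slowly varying Fermi gas. It is the sum of a gradient term and an explicit nonlocal term, an average over classical trajectories at the Fermi energy. Our analysis gives the gradient coefficient $10/81$ for weak modulations of the uniform gas, Sham's value $7/81$ when the interaction is cut off, and $9/81$ for a family of strongly modulated densities. In particular, the second-order gradient expansion of the exchange energy does not exist.
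\end{abstract}

\maketitle
\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

Consider $N$ fermions in $\R^3$ with Hamiltonian
$$
H_N=\sum_{i=1}^N\big(-h^2\Delta_{x_i}+V(x_i)\big)+\lambda\sum_{i<j}\frac1{|x_i-x_j|}.
$$
Density functional theory describes this system through the Levy--Lieb functional \cite{Levy,Lieb}, the lowest energy among antisymmetric wave functions with a given one-body density. This functional cannot be computed, and approximations to it are built on its behavior at slowly varying densities. The leading term is the Thomas--Fermi functional, as Gottschling and Nam proved in the sense of Gamma-convergence \cite{GotNam}. The functionals used in practice rely on the terms that follow, and we study the one that comes from exchange.

\subsection{Exchange energy and Dirac functional}

The Kohn--Sham state \cite{KohSha} of a density $\rho$ is the density matrix $0\le\gamma\le1$ of least kinetic energy with $\gamma(x,x)=\rho(x)$. Its Coulomb energy is the Hartree energy of $\rho$ plus the exchange energy
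$$
-\frac12\iint\frac{|\gamma(x,y)|^2}{|x-y|}\,dx\,dy .
$$
We omit spin, which changes none of the gradient coefficients below.

Kohn--Sham states with slowly varying density arise as follows. Let $V$ be smooth with $\sup V<0$, and put
$$
H=-h^2\Delta+V,\qquad \gamma_h=\1(H\le0),\qquad \rho_h(x)=\gamma_h(x,x).
$$
As a ground state of $H$, the projection $\gamma_h$ is the Kohn--Sham state of $\rho_h$. For the potentials considered below we will see that, locally uniformly with all derivatives,
\begin{equation}\label{eq:dens}
h^3\rho_h\to n=\frac{k^3}{6\pi^2}\quad\text{as }h\to0,\qquad\text{where } k=\sqrt{-V}.
\end{equation}
In microscopic units the density is thus close to $n(hx)$. The system is infinite, so we measure the exchange energy with a weight $\phi\in C_c^\infty(\R^3)$:
$$
X_h=\frac12\iint\phi(x)\frac{|\gamma_h(x,y)|^2}{|x-y|}\,dx\,dy .
$$
Dirac's approximation \cite{Dirac} is
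$$
X_h\approx c_D\int\phi\,\rho_h^{4/3},\qquad c_D=\frac34\Big(\frac6\pi\Big)^{1/3}.
$$
Both sides are of order $h^{-4}$.

\subsection{An open problem}

We work with two classes of potentials. Let $(x_t,\xi_t)$ be the flow of $p(x,\xi)=|\xi|^2+V(x)$, that is, $\dot x=2\xi$ and $\dot\xi=-\nabla V(x)$.

\medskip
\noindent{\bf Conditions on potentials.} {\em We assume that $V\in C^\infty(\R^3)$, that $\sup V<0$, and that one of the following holds.
\begin{itemize}
\item[(P)] $V(x)=V_1(x^1)+V_2(x^2)+V_3(x^3)$ with periodic $V_i$, and the translates of $\phi$ by the period lattice sum to $1$.
\item[(L)] $V$ is constant outside a ball, $\phi=1$ near $\supp\nabla V$, and there is $c>0$ such that all trajectories with energy near $0$ satisfy
\begin{equation}\label{eq:ball}
|x_t-x_0|\ge c|t|\quad\text{for all }t\in\R .
\end{equation}
\end{itemize}}

In case (P), $-X_h$ is the exchange energy per unit cell. Case (L) contains $V=-k_0^2+\eps U$ for every $U\in C_c^\infty(\R^3)$ and all small $\eps$, because the velocity then changes by $O(\eps)$ while a trajectory crosses the support of $U$.

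Since the work of Hohenberg, Kohn and Sham \cite{HohKoh,KohSha}, the error in Dirac's formula has been modeled by an expansion in gradients of the density. Its first term amounts to the following statement.

\begin{conjecture}[Gradient expansion of the exchange energy]\label{conj}
There is a continuous function $C:(0,\infty)\to\R$ such that, for all $V$ as above,
$$
X_h=c_D\int\phi\,\rho_h^{4/3}+h^{-2}\int\phi\,C(n)|\nabla n|^2+o(h^{-2}).
$$
\end{conjecture}

Let us recall what is known.

\medskip
\noindent 1) A term containing $\Delta n$ can be absorbed in $C$ by an integration by parts. Dimensional analysis predicts that the correction is $\mu h^{-2}\cG$ for a number $\mu$, where
\begin{equation}\label{eq:G}
\cG=c_D\int\phi\,n^{4/3}\Big(\frac{|\nabla n|}{2kn}\Big)^2=\frac9{128\pi^3}\int\phi\,\frac{|\nabla V|^2}{k^2}.
\end{equation}

\noindent 2) The value of $\mu$ has been disputed. Sham \cite{Sham} screened the interaction and found $\mu=7/81$, and Gross and Dreizler \cite{GroDre} obtained the same value from a formal expansion of the density matrix. Linear response theory with the bare interaction gives $\mu=10/81$ \cite{AntKle,KleLee,EngVos}. The latter number is imposed as an exact constraint on widely used functionals such as PBEsol and SCAN \cite{PBEsol,SCAN}.

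\medskip
\noindent 3) Perturbative computations have raised doubts about the existence of the expansion \cite{GelRas,SveBar}, and the question was taken up again very recently by Perdew et al.\ \cite{Perdew26}. The exchange energy \emph{density} was found not to have such an expansion \cite{ArmMat}. This does not decide the matter, since the energy density may contain singular terms with zero integral.

\medskip
\noindent 4) Dirac's term has been justified rigorously in several regimes \cite{Bach,GraSol,Friesecke}, and so has the local density approximation for the grand-canonical Levy--Lieb functional \cite{LLS}. The boundary correction for the free gas is computed in \cite{CorFri}, and the gradient expansion of the kinetic energy is studied in \cite{Kin26}. We know of no rigorous result on the term of order $h^{-2}$ in $X_h$ for nonconstant $V$.

\subsection{Main result}

We identify this term. Let
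$$
d\nu=\delta(p(x,\xi))\,dx\,d\xi=\tfrac12k(x)\,dx\,d\omega,\qquad \xi=k(x)\omega,\quad\omega\in\mathbb S^2,
$$
be the Liouville measure on the Fermi surface, and define
\begin{equation}\label{eq:J}
\cJ=\frac1{16\pi^4}\int_0^\infty\frac{dt}{t^2}\int\phi(x_0)\Big(\frac1{|x_t-x_0|}-\frac1{2|\xi_0|t}\Big)\,d\nu(x_0,\xi_0).
\end{equation}
We will see that the inner integral is $O(t^3)$ as $t\to0$ and $O(1/t)$ as $t\to\infty$.

\begin{theorem}[Second-order exchange energy]\label{thm:main}
Under {\rm (P)} or {\rm (L)}, as $h\to0$,
\begin{equation}\label{eq:main}
X_h=c_D\int\phi\,\rho_h^{4/3}+h^{-2}\Big(\frac8{81}\,\cG+\cJ\Big)+o(h^{-2}).
\end{equation}
\end{theorem}

The term $\cJ$ appears because the density matrix of a Fermi sea decays slowly. Pairs of points at macroscopic distance, joined by a classical trajectory, contribute at exactly the order of the gradient correction.

To compare \eqref{eq:main} with Conjecture \ref{conj}, put $\mu_{\rm eff}(V)=\frac8{81}+\cJ/\cG$.

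\begin{theorem}[Effective gradient coefficient]\label{thm:mu}
\leavevmode
\begin{itemize}
\item[(i)] {\rm (Weak modulation)} Let $k_0>0$ and let $U$ be a nonconstant sum of smooth periodic functions of one variable, as in {\rm (P)}. Then
$$
\lim_{\eps\to0}\mu_{\rm eff}(-k_0^2+\eps U)=\frac{10}{81}.
$$
\item[(ii)] {\rm (Strong modulation)} There are potentials $V_\delta$ in {\rm (P)}, depending only on $x^1$, such that
$$
\lim_{\delta\to0}\mu_{\rm eff}(V_\delta)=\frac9{81}.
$$
\end{itemize}
\end{theorem}

\begin{corollary}[No gradient expansion]\label{cor}
Conjecture \ref{conj} is false, already for smooth periodic densities that are bounded away from zero.
\end{corollary}

Thus $10/81$ is the correct coefficient when the density is slowly varying and also nearly constant, but slow variation alone is not enough. Sham's value is the correct one for an interaction with range between the two scales of the problem; see Theorem \ref{thm:short}.

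Our assumptions exclude turning points and returning trajectories, so atoms and general periodic potentials are not covered. In case (L) the window $\phi$ is fixed as $h\to0$. We make no claim about the correlation energy.

The proof combines two known mechanisms. Near the diagonal we justify the expansion of Kirzhnits that was used formally in \cite{GroDre}. Away from the diagonal we use a Szeg\H{o}-type limit, of the kind found in \cite{LRS}; see also \cite{DelLam}. Each region contributes much more than $h^{-2}$, and the main point is to match them with an error $o(h^{-2})$.

Section \ref{sec:short} treats the short-range part of the interaction. Theorem \ref{thm:main} is proved in Section \ref{sec:full}, and Theorem \ref{thm:mu} and Corollary \ref{cor} in Section \ref{sec:J}.

\section{Short-range exchange energy}\label{sec:short}

We write $\gamma=\gamma_h$, whose kernel is real and symmetric, and
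$$
m=\frac{x+y}2,\qquad z=x-y,\qquad r=|z|.
$$
In Sections \ref{sec:short} and \ref{sec:full} a prime denotes the derivative with respect to $k^2$. Under either of our conditions, every smooth function $g$ satisfies
\begin{equation}\label{eq:ibp}
\int g(k^2)\Delta\phi=\int g(k^2)\nabla\phi\cdot\nabla V=0,\qquad
\int\phi\,g(k^2)\Delta V=\int\phi\,g'(k^2)|\nabla V|^2 .
\end{equation}

Fix a smooth function $\chi$ with $\chi=1$ on $[0,1]$ and $\chi=0$ on $[2,\infty)$. Put
$$
\ell=h^{3/4},\qquad w_\ell(r)=\frac{1-\chi(r/\ell)}r .
$$
Splitting $1/r=\chi(r/\ell)/r+w_\ell(r)$, we write $X_h=X_h^{\rm sr}+X_h^{\rm lr}$. The first part does have a gradient expansion.

\begin{theorem}[Sham's coefficient]\label{thm:short}
Under {\rm (P)} or {\rm (L)}, the convergence \eqref{eq:dens} holds, and
$$
X_h^{\rm sr}=c_D\int\phi\,\rho_h^{4/3}-R_h+\frac7{81}h^{-2}\cG+o(h^{-2}),
$$
where
\begin{equation}\label{eq:R}
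R_h=\frac1{4\pi^3}\int\phi(x)\int_0^\infty\Big(\frac{k(x)^2}{h^2r^2}+\frac1{r^4}\Big)w_\ell(r)\,dr\,dx .
\end{equation}
\end{theorem}

The local term $R_h$ is the part of the uniform gas energy that is carried by $w_\ell$.

We use three standard tools.

\medskip
\noindent(T1) \emph{Functional calculus and Egorov's theorem} \cite{DimSjo,Zworski}. For $\psi\in C_c^\infty(\R)$, the operator $\psi(H)$ is pseudodifferential with principal symbol $\psi(p)$, and it is microlocalized in $\supp\psi(p)$. On bounded time intervals, conjugation by $e^{-itH/h}$ transports principal symbols and microlocal supports along the flow. Also, $(H+C)^{-2}(x,x)\le Ch^{-3}$ for large $C$, so for Borel functions $f$
\begin{equation}\label{eq:ker}
|f(H)(x,y)|\le Ch^{-3}\sup_E\,(1+|E|)^2|f(E)| .
\end{equation}

\noindent(T2) \emph{Smoothed Weyl law} \cite{DimSjo}. Let $A$ be a compactly microlocalized pseudodifferential operator with principal symbol $\sigma_A$, and let $\zeta\in C_c^\infty(\R)$. If $0$ is a regular value of $p$ and there is no closed trajectory of energy $0$, then
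$$
\Tr\Big(A\int\zeta(u)e^{-iuH/h}\,du\Big)=(2\pi h)^{-2}\Big(\zeta(0)\int\sigma_A\,d\nu+O(h)\Big).
$$
Moreover $\Tr\big(\1_{B_R}\1(|H-E|\le h)\big)\le C_Rh^{-2}$ for $E$ near $0$.

\medskip
\noindent(T3) \emph{Short-time propagator} \cite{Fujiwara}. There is $T_0>0$ such that, for $0<|t|\le T_0$ and every $J$,
\begin{equation}\label{eq:Fuj}
e^{-itH/h}(x,y)=(4\pi iht)^{-3/2}e^{iS/h}\big(a+O(h^J|t|^J)\big),\qquad a=\sum_{j<J}h^ja_j .
\end{equation}
Here $S=t^{-1}\int_0^1(\frac14|\dot q|^2-t^2V(q))\,ds$, where $\ddot q=-2t^2\nabla V(q)$, $q(0)=y$ and $q(1)=x$. The amplitudes are $a_0=\det(-2t\,\partial_x\partial_yS)^{1/2}$ and
$$
a_j=ita_0\int_0^1(a_0^{-1}\Delta_xa_{j-1})(st,q(s),y)\,ds .
$$

These formulas show that $tS$ and the $a_j$ are smooth up to $t=0$, that $tS$ and $a_0$ are even in $t$ and in $z$, and that $a_j=O(t^{j+2})$ for $j\ge1$. Taylor expansion gives
\begin{equation}\label{eq:Taylor}
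\begin{aligned}
S&=\frac{r^2}{4t}+tk^2-t\Omega,\qquad
\Omega=\frac{z\cdot\nabla^2V\,z}{24}+\frac{t^2|\nabla V|^2}{12}+O\big((r+|t|)^4\big),\\
a&=1+t^2\Big(\frac{\Delta V}6+O(r^2+t^2+h|t|)\Big),
\end{aligned}
\end{equation}
where $k$ and the derivatives of $V$ are evaluated at $m$. We take $T_0$ small and $J$ as large as needed, and we do not display the resulting errors $O(h^{J-3/2})$.

The first two lemmas reduce $\gamma$ to bounded times. In case (L), results of this kind go back to \cite{PopShu}.

\begin{lemma}[No return]\label{lem:return}
There are $c>0$ and an open interval $I\ni0$ such that \eqref{eq:ball} holds for all energies in $I$. Let $K\subset\R^3\times\R^3$ be compact, $T>c^{-1}\max_K|x-y|$, $\psi\in C_c^\infty(I)$ and $M>0$. Then the kernel of $\psi(H)e^{-itH/h}$ is $O(h^\infty)$ on $K$, uniformly for $T\le|t|\le h^{-M}$.
\end{lemma}

\begin{proof}
In case (P) the three energies $E_i=(\xi^i)^2+V_i(x^i)$ are conserved. If their sum is near $0$, one of them exceeds $\max V_i$ by a fixed amount. The corresponding velocity then stays away from zero, and \eqref{eq:ball} follows.

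Operator norm bounds between cutoff functions imply kernel bounds. Indeed, we may insert $\tilde\psi(H)$ on both sides, with $\tilde\psi=1$ on $\supp\psi$. The function $\tilde\psi(H)(x,\cdot)$ has $L^2$ norm $O(h^{-3/2})$, and norm $O(h^\infty)$ outside any fixed neighborhood of $x$. For bounded $t$ the claim therefore follows from \eqref{eq:ball} and (T1). It remains to find, for every large $R$, a time $T_1$ such that
\begin{equation}\label{eq:decay}
\big\|\1_{B_R}e^{-itH/h}\psi(H)\1_{B_R}\big\|=O(h^\infty)\quad\text{for }T_1\le t\le h^{-M}.
\end{equation}
Negative times follow by taking adjoints.

\medskip\noindent{\bf Case (L).} Let $H_0$ be the constant coefficient operator that equals $H$ outside $B_R$. By \eqref{eq:ball} and (T1), for large $T_1$ we have
$$
e^{-iT_1H/h}\psi(H)\1_{B_R}=A\,e^{-iT_1H/h}\psi(H)\1_{B_R}+O(h^\infty),
$$
where the symbol of $A$ has compact support in $\{|x|>R+1,\ x\cdot\xi>0\}$. On this support $|x+2s\xi|-R\ge c_1(1+s)$ for $s\ge0$. Non-stationary phase gives $\1_{B_R}e^{-isH_0/h}A=O(h^\infty)$ uniformly in $s\ge0$. By Duhamel's formula, $(e^{-isH/h}-e^{-isH_0/h})A=O(sh^\infty)$, and \eqref{eq:decay} follows.

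\medskip\noindent{\bf Case (P).} The operators $H_i=-h^2\partial_i^2+V_i$ commute. By the first paragraph, there are $f_i\in C_c^\infty((\max V_i,\infty))$ with $\psi(H)\prod_i(1-f_i(H_i))=0$. Since $\psi(H)$ is pseudolocal, it suffices to prove \eqref{eq:decay} in one dimension, with $H_i$ and $f_i$ in place of $H$ and $\psi$. We drop the index $i$.

Choose $\tilde f\in C_c^\infty((\max V,\infty);[0,1])$ equal to $1$ near $\supp f$. On $\supp\tilde f(p)$ we have $|\xi|\ge c_1>0$. Let $B=b(-ih\partial)$, where $b$ is smooth, $0\le b\le1$, $b=1$ for $\xi\ge c_1/2$, and $b=0$ for $\xi\le-c_1/2$. Then $[H,B]f(H)$ and $B(1-B)f(H)$ are $O(h^\infty)$.

Let $u_0$ be normalized and supported in $[-R,R]$, and put $u(t)=e^{-itH/h}Bf(H)u_0$. By Duhamel's formula,
$$
u(t)=\tilde f(H)Bu(t)+O(h^\infty)\quad\text{for }0\le t\le h^{-M}.
$$
Egorov's theorem gives $\1_{x<\alpha+1}e^{-i\tau H/h}\tilde f(H)B\1_{x>\alpha}=O(h^\infty)$, uniformly for $\alpha\in\R$ and $1/c_1\le\tau\le2/c_1$. Since $\|\tilde f(H)B\|\le1$, we obtain
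$$
\|\1_{x<\alpha+1}u(t+\tau)\|\le\|\1_{x<\alpha}u(t)\|+O(h^\infty).
$$
We start from $\alpha=-R-1$ at $t=0$ and iterate at most $O(h^{-M})$ times. This shows that $u(t)=O(h^\infty)$ on $[-R,R]$ for $T_1\le t\le h^{-M}$. The part with $1-B$ moves to the left and is treated in the same way.
\end{proof}

For an even real function $\eta\in C_c^\infty(\R)$ equal to $1$ near $0$, define
\begin{equation}\label{eq:Theta}
\Theta_\eta(\lambda)=\frac1{2\pi i}\int\frac{\eta(t)}{t-i0}e^{it\lambda}\,dt,\qquad\gamma^\eta=\Theta_\eta(-H/h).
\end{equation}
The function $\1_{\lambda\ge0}-\Theta_\eta(\lambda)$ is bounded and rapidly decreasing.

\begin{lemma}[Time cutoff]\label{lem:cut}
Let $K$ and $T$ be as in Lemma \ref{lem:return}, and let $\eta=1$ on $[-T,T]$. Then $\gamma(x,y)=\gamma^\eta(x,y)+O(h^\infty)$ on $K$.
\end{lemma}

\begin{proof}
Take $0\le\psi\in C_c^\infty(I)$ equal to $1$ near $0$. By \eqref{eq:ker} we only need to estimate $\psi(H)(\gamma-\gamma^\eta)$. Lemma \ref{lem:return} allows us to replace $\eta(t)$ by $\eta(h^Mt)$, that is, $\gamma^\eta$ by $\Theta_\eta(-H/h^{M+1})$.

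Choose $g\ge0$ with $g\ge1$ on $[-1,1]$ and $\hat g\in C_c^\infty$. Then
$$
|\1_{\lambda\ge0}-\Theta_\eta(\lambda)|\le C\sum_{j\in\mathbb Z}(1+j^2)^{-1}g(\lambda-j).
$$
The operator $\psi(H)g(-H/h^{M+1}-j)$ is the integral of $\psi(H)e^{-itH/h}$ against a function of size $O(h^M)$ supported in $|t|\le Ch^{-M}$. We use \eqref{eq:ker} for bounded $t$ and Lemma \ref{lem:return} for the other times. This shows that its kernel is $O(h^{M-3})$ on compact parts of the diagonal, uniformly in $j$. By the Cauchy--Schwarz inequality for the spectral measure, the kernel of $\psi(H)(\gamma-\Theta_\eta(-H/h^{M+1}))$ is $O(h^{M-3})$ on $K$. Since $M$ is arbitrary, the lemma follows.
\end{proof}

From now on fix $\eta_0$ supported in $(-T_0,T_0)$ and equal to $1$ on $[-T_0/2,T_0/2]$. For small $\delta_0>0$, the lemma and \eqref{eq:Fuj} give, locally uniformly in $m$ and for $r\le\delta_0$,
\begin{equation}\label{eq:rep}
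\gamma(x,y)=\frac1{2\pi i}\int\frac{\eta_0(t)}{t-i0}\,(4\pi iht)^{-3/2}e^{iS/h}a\,dt+O(h^\infty).
\end{equation}
Near $t=0$ the integral is interpreted through the identity
\begin{equation}\label{eq:Fourier}
(4\pi iht)^{-3/2}e^{ir^2/(4ht)}=(2\pi h)^{-3}\int e^{i(z\cdot\xi-t|\xi|^2)/h}\,d\xi,
\end{equation}
with the $t$-integration performed first.

The density matrix of the uniform gas is
\begin{equation}\label{eq:F}
F=F(k^2,r)=(2\pi h)^{-3}\int_{|\xi|\le k}e^{iz\cdot\xi/h}\,d\xi=\frac{\sin\lambda-\lambda\cos\lambda}{2\pi^2r^3},\qquad\lambda=\frac{kr}h .
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:short}]
{\bf Step 1 (The kernel for $r\le2\ell$).} We claim that
\begin{equation}\label{eq:Kir}
\gamma=F+F_2+O(h^{-1/4}),\qquad
F_2=-\frac{h^2}6\Delta V\,F''-\frac{z\cdot\nabla^2V\,z}{24}F'+\frac{h^2}{12}|\nabla V|^2F''',
\end{equation}
with $k$ and $V$ evaluated at $m$.

If $C_1$ is large and $C_1\ell\le|t|\le T_0$, then \eqref{eq:Taylor} shows that $\partial_tS$ is bounded below by a positive constant, and that $\partial_t^jS=O(|t|^{1-j})$. Each integration by parts in \eqref{eq:rep} gains a factor $h/|t|\le Ch^{1/4}$. We may therefore replace $\eta_0$ by $\eta_1(t)=\chi(|t|/(C_1\ell))$. On the support of $\eta_1$,
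$$
e^{-it\Omega/h}a=1+\frac{t^2\Delta V}6-\frac{it}h\Big(\frac{z\cdot\nabla^2V\,z}{24}+\frac{t^2|\nabla V|^2}{12}\Big)+t\,g(t),
$$
where
$$
|\partial_t^jg|\le C_j\ell^{-j}\big(\ell^3+\ell^4/h+\ell^5/h^2\big)\le C_j\ell^{-j}h^{7/4}.
$$
By \eqref{eq:Fourier}, the contribution of $tg$ to \eqref{eq:rep} is at most
$$
Ch^{-3}\int\ell h^{7/4}\Big(1+\frac\ell h\big|k^2-|\xi|^2\big|\Big)^{-2}d\xi\le Ch^{-1/4}.
$$
In the polynomial terms we can remove the cutoff $\eta_1$, again by non-stationary phase. The term $1$ then gives $F$, and each factor $t$ acts as $-ih\,\partial/\partial(k^2)$. This proves \eqref{eq:Kir}.

On the diagonal we obtain $\rho_h=\rho_0+\rho_2+O(h^{-1/4})$, where
$$
\rho_0=h^{-3}n,\qquad\rho_2=-\frac{h^2}6\Delta V\rho_0''+\frac{h^2}{12}|\nabla V|^2\rho_0''' .
$$
Expanding $e^{-it\Omega/h}a$ further gives in the same way an expansion of $h^3\rho_h$ in powers of $h$, to any order, with smooth coefficients. Elliptic regularity gives $\partial^\alpha(h^3\rho_h)=O(h^{-|\alpha|})$. Interpolating between the two proves \eqref{eq:dens}.

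\medskip\noindent
{\bf Step 2 (Reduction to three integrals).} By symmetry we may replace $\phi(x)$ in $X_h^{\rm sr}$ by
\begin{equation}\label{eq:phis}
\frac{\phi(x)+\phi(y)}2=\phi(m)+\frac18\,z\cdot\nabla^2\phi(m)\,z+O(r^4).
\end{equation}
We have $|F|\le Ch^{-1}(h+r)^{-2}$ and $|F_2|\le Ch^{-2}(h+r)$. Hence the term $F_2^2$ contributes $O(h^{-4}\ell^4)=O(h^{-1})$, and the remainder in \eqref{eq:Kir} contributes $O(h^{-5/4}|\log h|)$. The quadratic term in \eqref{eq:phis}, multiplied by $F^2$, integrates to zero by \eqref{eq:ibp}. All other products that contain the last two terms of \eqref{eq:phis} contribute $O(h^{-1})$. Thus
\begin{equation}\label{eq:sr1}
X_h^{\rm sr}=\int\phi(m)\int\frac{\chi(r/\ell)}r\Big(\frac12F^2+FF_2\Big)\,dz\,dm+o(h^{-2}).
\end{equation}
Average over the direction of $z$ and use \eqref{eq:ibp}. This replaces $FF_2$ by $|\nabla V|^2$ times
$$
-\frac{h^2}6(FF'')'-\frac{r^2}{72}(FF')'+\frac{h^2}{12}FF'''
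=-\frac{h^2}{24}(F^2)'''+\frac{h^2}{24}\big((F')^2\big)'-\frac{r^2}{144}(F^2)''.
$$
Let $I_0$, $I_1$ and $I_2$ be the integrals over $z$ of $F^2$, $(F')^2$ and $r^2F^2$ against $\chi(r/\ell)/r$. Then \eqref{eq:sr1} becomes
\begin{equation}\label{eq:sr2}
X_h^{\rm sr}=\frac12\int\phi I_0+\int\phi|\nabla V|^2\Big(-\frac{h^2}{24}I_0'''+\frac{h^2}{24}I_1'-\frac1{144}I_2''\Big)+o(h^{-2}).
\end{equation}

\noindent
{\bf Step 3 (Evaluation).} Put $\Lambda=k\ell/h$, which is of order $h^{-1/4}$. The identities in this step hold up to errors that are $O(h^\infty)$ together with their derivatives in $k^2$. We have
$$
(\sin\lambda-\lambda\cos\lambda)^2=\tfrac12(1+\lambda^2)+\text{terms of the form }P(\lambda)e^{\pm2i\lambda},
$$
with polynomials $P$. The oscillating terms are negligible against smooth cutoffs supported in $\lambda\ge\Lambda$. Since $\int_0^\infty(\sin\lambda-\lambda\cos\lambda)^2\lambda^{-5}d\lambda=\frac14$,
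$$
I_0=\frac{k^4}{4\pi^3h^4}-\frac1{2\pi^3}\int_0^\infty\Big(\frac{k^2}{h^2r^2}+\frac1{r^4}\Big)w_\ell(r)\,dr .
$$
This is a quadratic polynomial in $k^2$. So $I_0'''=0$, and $\frac12\int\phi I_0=c_D\int\phi\rho_0^{4/3}-R_h$.

Next, $F'=\sin\lambda/(4\pi^2h^2r)$. Differentiating the following integrals in $\Lambda$, we find constants $C_2,C_3,C_4$, depending only on $\chi$, such that
\begin{align*}
I_1&=\frac1{4\pi^3h^4}\int_0^\infty\chi\Big(\frac\lambda\Lambda\Big)\frac{\sin^2\lambda}\lambda\,d\lambda=\frac1{4\pi^3h^4}\Big(\frac12\log\Lambda+C_2\Big),\\
I_2&=\frac{k^2}{\pi^3h^2}\int_0^\infty\chi\Big(\frac\lambda\Lambda\Big)\frac{(\sin\lambda-\lambda\cos\lambda)^2}{\lambda^3}\,d\lambda=\frac{k^2}{\pi^3h^2}\Big(\frac12\log\Lambda+C_3+\frac{C_4}{\Lambda^2}\Big).
\end{align*}
Hence $I_1'=(16\pi^3h^4k^2)^{-1}$ and $I_2''=(4\pi^3h^2k^2)^{-1}$. As $\frac1{384}-\frac1{576}=\frac1{1152}$, equation \eqref{eq:sr2} reads
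\begin{equation}\label{eq:sr3}
X_h^{\rm sr}=c_D\int\phi\rho_0^{4/3}-R_h+\frac1{1152\pi^3h^2}\int\phi\frac{|\nabla V|^2}{k^2}+o(h^{-2}).
\end{equation}

Finally, $\fr43c_D\rho_0^{1/3}=k/(\pi h)$. Since $k\rho_0''$ is constant and $\rho_0'''=-(16\pi^2h^3k^3)^{-1}$, we get from \eqref{eq:ibp}
$$
c_D\int\phi\big(\rho_h^{4/3}-\rho_0^{4/3}\big)=\int\phi\,\frac{k\rho_2}{\pi h}+o(h^{-2})=-\frac1{192\pi^3h^2}\int\phi\frac{|\nabla V|^2}{k^2}+o(h^{-2}).
$$
Inserting this in \eqref{eq:sr3} gives the coefficient $\frac1{1152}+\frac1{192}=\frac7{1152}=\frac7{81}\cdot\frac9{128}$. By \eqref{eq:G}, this is the claim.
\end{proof}

\section{Full exchange energy}\label{sec:full}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Theorem \ref{thm:short}, it remains to show that
\begin{equation}\label{eq:goal}
X_h^{\rm lr}=\frac12\iint\phi(x)\gamma(x,y)^2w_\ell(r)\,dx\,dy=R_h+h^{-2}\Big(\frac1{81}\cG+\cJ\Big)+o(h^{-2}).
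\end{equation}

\noindent{\bf Step 1 (Macroscopic distances).} Define a measure $\mathcal M$ on $\{x\ne y\}$ by
$$
\iint W\,d\mathcal M=\frac1{16\pi^4}\int_\R\frac{dt}{t^2}\int W(x_0,x_t)\,d\nu .
$$
It is locally finite by \eqref{eq:ball}. We claim that
\begin{equation}\label{eq:Szego}
h^2\iint W\gamma^2\,dx\,dy\to\iint W\,d\mathcal M\qquad\text{for all }W\in C_c(\{x\ne y\}).
\end{equation}
The measures are positive, so it suffices to take $W=f(x)g(y)$, where $f,g\in C_c^\infty$ are real and have disjoint supports.

Let $\psi\in C_c^\infty(I)$ be real and equal to $1$ near $0$. The operator $\gamma(1-\psi(H))$ is a smooth compactly supported function of $H$, so its kernel is $O(h^\infty)$ on $\supp W$. By Lemma \ref{lem:cut} and its proof, we may thus replace $\gamma$ by $\gamma^\eta\psi(H)$. By (T1), small times in \eqref{eq:Theta} contribute $O(h^\infty)$ on $\supp W$. So $\gamma$ may be replaced by
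$$
Y=\frac1{2\pi i}\int\zeta(t)e^{-itH/h}\psi(H)\,dt .
$$
Here $\zeta\in C_c^\infty(\R\setminus\{0\})$ is real, and $\zeta(t)=1/t$ whenever a trajectory of energy $0$ joins $\supp f$ and $\supp g$ in time $\pm t$. Put $A_t=\psi(H)f\psi(H)e^{-itH/h}ge^{itH/h}$. Then
$$
\iint W|Y(x,y)|^2=\Tr(fYgY^*)=\frac1{4\pi^2}\int\zeta(t)\Tr\Big(A_t\int\zeta(t-u)e^{-iuH/h}\,du\Big)dt .
$$
The principal symbol of $A_t$ is $\psi(p)^2f(x_0)g(x_{-t})$. Now (T2), which applies by \eqref{eq:ball}, gives \eqref{eq:Szego}.

We also need a bound at large distances. Let $\supp\phi\subset B_R$, and let $\eta$ have very small support. By (T1), the Hilbert--Schmidt norm of $\1_{B_R}\gamma^\eta\1_{|y|>R+1}$ is $O(h^\infty)$. By the last statement of (T2) and \eqref{eq:ker}, the squared Hilbert--Schmidt norm of $\1_{B_R}(\gamma-\gamma^\eta)$ is $O(h^{-2})$. Hence, for $L>2R+1$,
\begin{equation}\label{eq:tail}
h^2\iint_{r>L}|\phi(x)|\frac{\gamma(x,y)^2}r\,dx\,dy\le\frac CL .
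\end{equation}

\noindent{\bf Step 2 (Intermediate distances).} Let $\ell\le r\le\delta_0$, and substitute $t=r\tau$ in \eqref{eq:rep}. By \eqref{eq:Taylor},
\begin{equation}\label{eq:scaled}
S=r\Big(\frac1{4\tau}+k^2\tau-r^2\tau\tilde\Omega\Big),\qquad a=1+r^2\tilde a .
\end{equation}
For bounded $\tau$, the functions $\tilde\Omega$ and $\tilde a$ are smooth in $(\tau,m,r,z/r)$ up to $r=0$. The first is independent of $h$, and the second is independent of $h$ up to $O(hr)$.

For small $\delta_0$ the phase has exactly two critical points $\tau=\pm(2k)^{-1}+O(r^2)$, and they are nondegenerate. The large parameter is $r/h\ge h^{-1/4}$, so the complement of a neighborhood of these points contributes $O(h^\infty)$. The two points give complex conjugate contributions. Stationary phase yields
$$
\gamma=\frac2{hr^2}\,{\rm Re}\big(e^{i\sigma/h}b\big)+O(h^\infty),\qquad\sigma=r\big(k+O(r^2)\big),
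$$
where all derivatives $(r\partial_r)^jb$ are bounded.

To describe $b$, regard the two explicit factors $r^2$ in \eqref{eq:scaled} as an independent small parameter. The coefficients of the stationary phase expansion depend smoothly on this parameter. When it vanishes, the integral is $F$ up to $O(h^\infty)$. By \eqref{eq:F} we conclude that
$$
b=-\frac1{4\pi^2}\Big(k+\frac{ih}r\Big)+r^2b_1+O(hr),
$$
with $b_1$ bounded and independent of $h$. Therefore
\begin{equation}\label{eq:mid}
\gamma^2=\frac{\kappa(x,y)}{h^2}+\frac1{8\pi^4r^6}+O\Big(\frac1{hr^3}\Big)+\frac2{h^2r^4}\,{\rm Re}\big(e^{2i\sigma/h}b^2\big),
\end{equation}
where $\kappa$ is independent of $h$.

At fixed $m$ and $z/r$, the derivative $\partial_r\sigma$ is bounded below by a positive constant. So the last term of \eqref{eq:mid} contributes $O(h^\infty)$ against the smooth weights that we use. Comparing \eqref{eq:mid} with \eqref{eq:Szego} shows that $d\mathcal M=\kappa\,dx\,dy$ for $0<r<\delta_0$.

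Now split $X_h^{\rm lr}$ with a fixed smooth cutoff in $r$. Use \eqref{eq:mid} for $r\le\delta_0$, and \eqref{eq:Szego} and \eqref{eq:tail} for $r\ge\delta_0/2$. The third term of \eqref{eq:mid} contributes $O(h^{-1}\ell^{-1})=O(h^{-7/4})$. The second term gives the $r^{-4}$ part of \eqref{eq:R}, up to $O(1)$. The other part of \eqref{eq:R} equals
$$
\frac1{16\pi^4h^2}\int_0^\infty\frac{dt}{t^2}\int\phi(x_0)\,w_\ell(2kt)\,d\nu,\qquad k=k(x_0).
$$
Using time reversal in the definition of $\mathcal M$, we arrive at
\begin{equation}\label{eq:lr}
X_h^{\rm lr}=R_h+\frac1{16\pi^4h^2}\int_0^\infty\frac{P_\ell(t)}{t^2}\,dt+o(h^{-2}),
\end{equation}
where
$$
P_\ell(t)=\int\phi(x_0)\big(w_\ell(|x_t-x_0|)-w_\ell(2kt)\big)\,d\nu .
$$

\noindent{\bf Step 3 (The classical integral).} Let $P_0$ be defined like $P_\ell$, with $w_0(r)=1/r$. It is the inner integral in \eqref{eq:J}. By \eqref{eq:ball} we have $|P_\ell(t)|\le C/t$ for all $\ell\ge0$, so the integral over $t\ge1$ converges as $\ell\to0$.

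For $t\le1$ we use that $\nu$ is invariant under the flow and under time reversal:
$$
\int\phi(x_0)w_\ell(|x_t-x_0|)\,d\nu=\int\frac{\phi(x_{t/2})+\phi(x_{-t/2})}2\,w_\ell\big(|x_{t/2}-x_{-t/2}|\big)\,d\nu .
$$
Since $\dddot x=-2\nabla^2V\,\dot x$, Taylor expansion gives
\begin{align}
|x_{t/2}-x_{-t/2}|&=2kt\Big(1-\frac{t^2}{12}\,\omega\cdot\nabla^2V\,\omega+O(t^4)\Big),\label{eq:chord}\\
\frac{\phi(x_{t/2})+\phi(x_{-t/2})}2&=\phi+\frac{t^2}8\big(4k^2\,\omega\cdot\nabla^2\phi\,\omega-2\nabla\phi\cdot\nabla V\big)+O(t^4).\nonumber
\end{align}
The $t^2$ term in the second line integrates to zero against any function of $k$, by \eqref{eq:ibp}. Moreover $|r^j\partial_r^jw_\ell|\le C_j/r$ uniformly in $\ell$. Averaging over $\omega$, we get
\begin{equation}\label{eq:Pl}
P_\ell(t)=-\frac{\pi t^2}{18}\int\phi\,k\,\Delta V\,(r\partial_rw_\ell)(2kt)\,dx+Q_\ell(t),\qquad|Q_\ell(t)|\le Ct^3,
\end{equation}
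uniformly in $\ell\ge0$.

For $\ell=0$ the first term is a multiple of $\int\phi\Delta V=0$. Hence $P_0=Q_0=O(t^3)$, as claimed after \eqref{eq:J}. For each $t>0$ we have $Q_\ell(t)=Q_0(t)$ once $\ell$ is small. So $\int_0^1Q_\ell\,t^{-2}dt\to\int_0^1P_0\,t^{-2}dt$ by dominated convergence.

For small $\ell>0$,
$$
\int_0^1(r\partial_rw_\ell)(2kt)\,dt=\frac1{2k}\Big(1-\int_0^{2k}w_\ell(r)\,dr\Big)=\frac{C_\ell-\log k}{2k},
$$
where $C_\ell$ does not depend on $k$. By \eqref{eq:ibp}, the first term of \eqref{eq:Pl} therefore contributes
$$
\frac\pi{36}\int\phi\,\Delta V\log k=\frac\pi{72}\int\phi\frac{|\nabla V|^2}{k^2}=16\pi^4\,\frac{\cG}{81}.
$$
Thus $\int_0^\infty P_\ell\,t^{-2}dt\to16\pi^4(\cG/81+\cJ)$. Together with \eqref{eq:lr}, this proves \eqref{eq:goal}.
\end{proof}

\section{The nonlocal term}\label{sec:J}

In this section $V$ is of class (P). We drop $\phi$ and integrate over one period cell, viewed as a torus. Let $v=2\xi$, and let a bar denote the average along a trajectory over a time interval of length $t$. Then
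\begin{equation}\label{eq:A}
16\pi^4\cJ=\int_0^\infty\frac{A(t)}{t^3}\,dt,\qquad A(t)=\int\Big(\frac1{|\bar v|}-\frac1{|v_0|}\Big)\,d\nu .
\end{equation}
As $\nu$ is invariant, the position of the time interval does not matter. By \eqref{eq:G},
\begin{equation}\label{eq:conv}
16\pi^4\,\frac\cG{81}=\frac\pi{72}\int\frac{|\nabla V|^2}{k^2}.
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:mu}]
{\bf Weak modulation.} Average over $[0,t]$, and put $f(v)=1/|v|$. By invariance, $A(t)=\int(f(\bar v)-\overline{f(v)})\,d\nu$. Conservation of the three energies $E_i$ gives, for $0\le s\le t$,
\begin{equation}\label{eq:dv}
|v_s^i-v_0^i|\le C\min\big(\eps t,\ \eps/|\omega^i|,\ \sqrt\eps\,\big).
\end{equation}
For small $\eps$ the velocities thus stay in a small ball on which $f$ is smooth. Let $\Gamma=\overline{(v-\bar v)\otimes(v-\bar v)}$. Taylor's formula gives
\begin{equation}\label{eq:cov}
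A(t)=-\frac12\int\Big(\Tr\big(\nabla^2f(v_0)\Gamma\big)+O\big(\sup_{s\le t}|v_s-v_0|^3\big)\Big)\,d\nu .
\end{equation}
Since $\int_{\mathbb S^2}\min(t,1/|\omega^i|)^2d\omega\le Ct$, we get $|A(t)|\le C\eps^2t$. For $t\le1$ we have $\Gamma=\frac13t^2\nabla V\otimes\nabla V+O(\eps^2t^3)$. The spherical average of $\nabla^2f$ vanishes, because $f$ is harmonic. So $|A(t)|\le C\eps^2t^3$ for $t\le1$. By dominated convergence, it suffices to compute $\lim\eps^{-2}A(t)$ for fixed $t$.

Write $U=\sum_qU_qe^{iq\cdot x}$. For fixed $t$,
$$
v_s-v_0=-2\eps\int_0^s\nabla U(x_0+s'v_0)\,ds'+O(\eps^2).
$$
Hence the average of $\eps^{-2}\Gamma$ over $x_0$ tends to
$$
4t^2\sum_q|U_q|^2g(t\,q\cdot v_0)\,q\otimes q,\qquad g(u)=\frac1{u^2}\Big(1-\frac{\sin^2(u/2)}{(u/2)^2}\Big).
$$
Here $g$ is smooth and even, $g(0)=1/12$, and $g(u)=O(u^{-2})$ at infinity. If $\theta$ is the cosine of the angle between $q$ and $v_0$, then $q\cdot\nabla^2f(v_0)\,q=|q|^2(3\theta^2-1)/|v_0|^3$. We have $\int_0^1(3\theta^2-1)\,d\theta=0$, so Frullani's formula gives, for every $\alpha>0$,
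$$
\int_0^\infty\frac{dt}t\int_0^1(3\theta^2-1)g(\alpha\theta t)\,d\theta=-g(0)\int_0^1(3\theta^2-1)\log\theta\,d\theta=-\frac1{18}.
$$
The total angular mass of $\nu$ tends to $2\pi k_0$, and $|v_0|\to2k_0$. From \eqref{eq:A} and \eqref{eq:cov} we conclude that
$$
\lim_{\eps\to0}\frac{16\pi^4\cJ}{\eps^2}=\frac12\cdot2\pi k_0\cdot\frac4{(2k_0)^3}\cdot\frac1{18}\int|\nabla U|^2=\frac\pi{36k_0^2}\int|\nabla U|^2 .
$$
By \eqref{eq:conv} this means $\cJ/\cG\to2/81$, which proves (i).

\medskip\noindent
{\bf Strong modulation.} Write $y=x^1$, and take the two transverse periods equal to $1$. Fix a smooth even function $W\le-1$ on $\R$ with $W(y)=-|y|$ for $|y|\ge2$. For $0<\delta<1/8$, let $V_\delta$ be a smooth even function of period $4$ such that
$$
V_\delta(y)=\delta W(y/\delta)\quad\text{for }|y|\le1,
$$
and such that $V_\delta$ is at most $-1$ and independent of $\delta$ for $1\le|y|\le2$. Then $V_\delta\le-\delta$, and
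\begin{equation}\label{eq:Gdelta}
\int\frac{|\nabla V_\delta|^2}{k^2}=2\log\frac1\delta+O(1).
\end{equation}

We now average over $[-t/2,t/2]$. Let $\xi$ be the momentum in the direction $y$, and let $E=\xi^2+V_\delta(y)$. The transverse momentum is conserved and has square $-E$. Integrating it out gives
\begin{equation}\label{eq:A1}
A(t)=\frac\pi2\iint_{E<0}\Big(\frac1{\sqrt{\bar\xi^{\,2}-E}}-\frac1{\sqrt{\xi^2-E}}\Big)\,dy\,d\xi .
\end{equation}
Both terms lie between $0$ and $(-E)^{-1/2}$, and the integral of this function over $\xi$ is $\pi$. So $|A(t)|\le C$, uniformly in $t$ and $\delta$.

The integrand vanishes if the trajectory stays in a region where the potential is affine, because then $\bar\xi=\xi$. Fix a small $t_1>0$, independent of $\delta$. For $t\le t_1$, split \eqref{eq:A1} at $|y|=1/2$. The outer part is independent of $\delta$. By \eqref{eq:chord} it equals
$$
\frac{\pi t^2}{36}\int_{1/2}^{7/2}\partial_y^2V_\delta\,dy+O(t^4)=\frac{\pi t^2}{18}+O(t^4).
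$$
By scaling, the inner part equals $\delta A_*(t/\sqrt\delta)$, where $A_*$ is given by \eqref{eq:A1} for the potential $W$ on the whole line. Since $\int_\R\partial_y^2W=-2$, the same expansion gives
$$
A_*(\tau)=-\frac{\pi\tau^2}{18}+O(\tau^4)\quad\text{for }\tau\le1 .
$$

We claim that $|A_*(\tau)|\le C\tau$ for $\tau\ge1$. Only trajectories that meet $|y|\le2$ during the time interval contribute. Their initial points fill an area $O(\tau)$, because the region $\{|y|\le2,\ E<0\}$ has finite area and finite flux through its boundary. The integrand is bounded, as we now check. First, $\xi^2-E=-W\ge1$. Next, $\bar\xi^{\,2}-E\ge1$. This is clear if $E\le-1$. If $E>-1$, the momentum keeps its sign and its square stays above $E+1$. This proves the claim.

Altogether, $A(t)=O(t^4/\delta)$ for $t\le\sqrt\delta$, and
$$
A(t)=\frac{\pi t^2}{18}+O\big(t^4+\sqrt\delta\,t\big)\quad\text{for }\sqrt\delta\le t\le t_1 .
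$$
Inserting these bounds in \eqref{eq:A}, we obtain
$$
16\pi^4\cJ=\frac\pi{18}\int_{\sqrt\delta}^{t_1}\frac{dt}t+O(1)=\frac\pi{36}\log\frac1\delta+O(1).
$$
By \eqref{eq:conv} and \eqref{eq:Gdelta} this means $\cJ/\cG\to1/81$, which proves (ii).
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
Suppose that Conjecture \ref{conj} holds. By Theorem \ref{thm:main},
$$
\int C(n)|\nabla n|^2=\mu_{\rm eff}(V)\,\cG
$$
for every nonconstant $V$ in (P). Take $V=-k_0^2+\eps U$, divide by $\eps^2$, and let $\eps\to0$. Since $k_0$ is arbitrary, Theorem \ref{thm:mu} (i) and the continuity of $C$ force
$$
C(n)=\frac{10}{81}\,\frac{c_D\,n^{4/3}}{(2kn)^2},\qquad k=(6\pi^2n)^{1/3},
$$
for all $n>0$. Hence $\mu_{\rm eff}(V)=10/81$ for every nonconstant $V$ in (P). By Theorem \ref{thm:mu} (ii), this fails for $V_\delta$ with any sufficiently small fixed $\delta$. The corresponding density profile is smooth, periodic and bounded away from zero.
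\end{proof}

\begin{thebibliography}{99}

\bibitem{AntKle} P. R. Antoniewicz and L. Kleinman, Kohn--Sham exchange potential exact to first order in $\rho(K)/\rho_0$, Phys. Rev. B 31 (1985), 6779.

\bibitem{ArmMat} R. Armiento and A. E. Mattsson, Subsystem functionals in density-functional theory: Investigating the exchange energy per particle, Phys. Rev. B 66 (2002), 165117.

\bibitem{Bach} V. Bach, Accuracy of mean field approximations for atoms and molecules, Comm. Math. Phys. 155 (1993), 295--310.

\bibitem{CorFri} T. Carvalho Corso and G. Friesecke, Next-order correction to the Dirac exchange energy of the free electron gas in the thermodynamic limit and generalized gradient approximations, J. Math. Phys. 65 (2024).

\bibitem{DelLam} A. Deleporte and G. Lambert, Universality for free fermions and the local Weyl law for semiclassical Schr\"odinger operators, arXiv:2109.02121.

\bibitem{DimSjo} M. Dimassi and J. Sj\"ostrand, \emph{Spectral Asymptotics in the Semi-Classical Limit}, Cambridge University Press, 1999.

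\bibitem{Dirac} P. A. M. Dirac, Note on exchange phenomena in the Thomas atom, Proc. Cambridge Philos. Soc. 26 (1930), 376--385.

\bibitem{EngVos} E. Engel and S. H. Vosko, Wave-vector dependence of the exchange contribution to the electron-gas response functions: An analytic derivation, Phys. Rev. B 42 (1990), 4940.

\bibitem{Friesecke} G. Friesecke, Pair correlations and exchange phenomena in the free electron gas, Comm. Math. Phys. 184 (1997), 143--171.

\bibitem{Fujiwara} D. Fujiwara, Remarks on convergence of the Feynman path integrals, Duke Math. J. 47 (1980), 559--600.

\bibitem{GelRas} D. J. W. Geldart and M. Rasolt, Exchange and correlation energy of an inhomogeneous electron gas at metallic densities, Phys. Rev. B 13 (1976), 1477.

\bibitem{GotNam} N. Gottschling and P. T. Nam, Convergence of Levy--Lieb to Thomas--Fermi density functional, arXiv:1807.00538.

\bibitem{Kin26} \emph{Gradient expansion of the kinetic energy functional on the torus}, arXiv:2612.07447.

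\bibitem{GraSol} G. M. Graf and J. P. Solovej, A correlation estimate with applications to quantum systems with Coulomb interactions, Rev. Math. Phys. 6 (1994), 977--997.

\bibitem{GroDre} E. K. U. Gross and R. M. Dreizler, Gradient expansion of the Coulomb exchange energy, Z. Phys. A 302 (1981), 103--106.

\bibitem{HohKoh} P. Hohenberg and W. Kohn, Inhomogeneous electron gas, Phys. Rev. 136 (1964), B864.

\bibitem{KleLee} L. Kleinman and S. Lee, Gradient expansion of the exchange-energy density functional: Effect of taking limits in the wrong order, Phys. Rev. B 37 (1988), 4634.

\bibitem{KohSha} W. Kohn and L. J. Sham, Self-consistent equations including exchange and correlation effects, Phys. Rev. 140 (1965), A1133.

\bibitem{LRS} A. Laptev, D. Robert and Yu. Safarov, Remarks on the paper of V. Guillemin and K. Okikiolu ``Subprincipal terms in Szeg\"o estimates'', Math. Res. Lett. 5 (1998), 57--61.

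\bibitem{Levy} M. Levy, Universal variational functionals of electron densities, first-order density matrices, and natural spin-orbitals and solution of the $v$-representability problem, Proc. Natl. Acad. Sci. USA 76 (1979), 6062--6065.

\bibitem{LLS} M. Lewin, E. H. Lieb and R. Seiringer, The local density approximation in density functional theory, arXiv:1903.04046.

\bibitem{Lieb} E. H. Lieb, Density functionals for Coulomb systems, Int. J. Quantum Chem. 24 (1983), 243--277.

\bibitem{PBEsol} J. P. Perdew et al., Restoring the density-gradient expansion for exchange in solids and surfaces, Phys. Rev. Lett. 100 (2008), 136406.

\bibitem{Perdew26} J. P. Perdew, T. Lebeda, R. Maniar, C. Shahi, A. Ruzsinszky and J. Sun, Is there a density-gradient expansion for the electronic exchange energy?, arXiv:2610.07201.

\bibitem{PopShu} G. S. Popov and M. A. Shubin, Asymptotic expansion of the spectral function for second-order elliptic operators in $\R^n$, Funct. Anal. Appl. 17 (1983), 193--200.

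\bibitem{Sham} L. J. Sham, Approximations of the exchange and correlation potentials, in \emph{Computational Methods in Band Theory}, Plenum, 1971, 458--468.

\bibitem{SCAN} J. Sun, A. Ruzsinszky and J. P. Perdew, Strongly constrained and appropriately normed semilocal density functional, Phys. Rev. Lett. 115 (2015), 036402.

\bibitem{SveBar} P. S. Svendsen and U. von Barth, On the gradient expansion of the exchange energy within linear response theory and beyond, Int. J. Quantum Chem. 56 (1995), 351--361.

\bibitem{Zworski} M. Zworski, \emph{Semiclassical Analysis}, American Mathematical Society, 2012.

\end{thebibliography}

\end{document}
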